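\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,mathrsfs}
\usepackage{hyperref}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\bF}{\mathbf{F}}
\newcommand{\OOO}{\mathscr{O}}
\newcommand{\LLL}{\mathscr{L}}
\newcommand{\Alt}{\mathfrak{A}}
\newcommand{\Sym}{\mathfrak{S}}
\newcommand{\mumu}{\boldsymbol{\mu}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Am}{\operatorname{Am}}
\newcommand{\Br}{\operatorname{Br}}
\newcommand{\Cr}{\operatorname{Cr}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\PGL}{\operatorname{PGL}}
\newcommand{\PSL}{\operatorname{PSL}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\ord}{\operatorname{ord}}

\swapnumbers
\theoremstyle{plain}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{lemma}[subsection]{Lemma}
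\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{corollary}[subsection]{Corollary}
\theoremstyle{definition}
\newtheorem{question}[subsection]{Question}
\newtheorem{definition}[subsection]{Definition}
\newtheorem{example}[subsection]{Example}

\title{Large finite groups acting on rationally connected threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine, up to finitely many exceptions, which finite groups act faithfully on complex rationally connected threefolds. They form seven families, described in terms of actions on rational surfaces and on a torus, and every exception has order at most $10^{42}$. For conic bundles and del Pezzo fibrations the classification has no exceptions. We also show that infinitely many of these groups do not embed into the space Cremona group.
\end{abstract}

\maketitle
\tableofcontents

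\section{Introduction}

The finite groups that act on rational surfaces, that is, the finite subgroups of the plane Cremona group $\Cr_2(\CC)$, were described by Dolgachev and Iskovskikh \cite{DI}. Their list consists of several infinite series and finitely many further groups. In dimension three, the natural counterpart of this problem was posed by Blanc, Cheltsov, Duncan and Prokhorov.

\begin{question}[{\cite{BCDP}}]\label{question}
Which finite groups admit a faithful action on a rationally connected threefold?
\end{question}

So far this question has been answered for special classes of groups. Simple groups were treated by Prokhorov \cite{Pro12}, quasi-simple groups other than $2.\Alt_6$ and $6.\Alt_6$ in \cite{BCDP}, and almost simple groups by Fuentes \cite{Fuentes}. The abelian case was completed by Loginov \cite{Loginov}, following joint work with Pinardin and Zhang \cite{LPZ}. For arbitrary groups one has necessary conditions, notably the Jordan bound of Prokhorov and Shramov \cite{PS}.

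In this paper we answer Question~\ref{question} for all but finitely many groups. To state the answer, suppose that a finite group $G$ acts on a smooth projective surface $S$ with kernel $N$. We say that a pair $(g,h)$ of elements of $G$ is \emph{tied} if $[g,h]\in N$ and $h$ preserves a connected component of the fixed locus of $g$ in~$S$.

\begin{definition}\label{def:types}
A finite group $G$ is of \emph{conic type} if
\begin{itemize}
\item[(C1)] $G$ embeds into $\Cr_2(\CC)\times\PGL_2(\CC)$,
\end{itemize}
or if $G$ acts on a smooth projective rational surface with kernel $N$, and one of the following holds:
\begin{itemize}
\item[(C2)] $N\simeq\mumu_2$;
\item[(C3)] $N\simeq\mumu_2^2$, and $[g,h]\in\langle z\rangle$ for every involution $z\in N$ and every tied pair $(g,h)$ in the centralizer of $z$;
\item[(C4)] $N$ is a cyclic group $M$ of order at least $3$ or a dihedral group with such a rotation subgroup $M$, every element of $G$ centralizes or inverts $M$, and every tied pair in the centralizer of $M$ commutes.
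\end{itemize}
It is of \emph{del Pezzo type} if it has a normal subgroup $N$ such that $G/N$ embeds into $\PGL_2(\CC)$, the group $N$ acts faithfully on a smooth del Pezzo surface $S$, and one of the following holds:
\begin{itemize}
\item[(D1)] $K_S^2\geqslant5$, and every automorphism of $N$ given by conjugation in $G$ is also given by conjugation in $\Aut(S)$;
\item[(D2)] $K_S^2\leqslant4$, and the characters of $N$ on $H^0(S,-mK_S)$, $1\leqslant m\leqslant6$, are invariant under conjugation by $G$.
\end{itemize}
It is of \emph{toric type} if
\begin{itemize}
\item[(T)] $G$ embeds into $(\CC^*)^3\rtimes\GL_3(\ZZ)$.
\end{itemize}
\end{definition}

Our main result is the following.

\begin{theorem}\label{theorem:main}
A finite group of order greater than $10^{42}$ acts faithfully on a rationally connected threefold if and only if it is of conic, del Pezzo or toric type. Moreover, groups of these types admit such an action whatever their order.
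\end{theorem}

The bound on the order is needed only for Fano threefolds. For the other two outcomes of the equivariant Minimal Model Program the answer is complete.

\begin{theorem}\label{theorem:fibrations}
Let $G$ be any finite group. There exists a $G$-conic bundle over a rational surface if and only if $G$ is of conic type. There exists a $G$-del Pezzo fibration over $\PP^1$ if and only if $G$ is of del Pezzo type.
\end{theorem}

It is classical that a group acting on a fibration is an extension of a group acting on the base by a group acting on a fibre. Theorem~\ref{theorem:fibrations} says exactly which extensions occur. Over $\PP^1$ only the outer action on the kernel matters. Over a surface there is one further obstruction, and it disappears when the kernel has order $2$.

Some groups are known to act on rationally connected threefolds without acting on rational ones: $\PSL_2(\bF_{11})$, $\Sym_7$ and four abelian groups (see \cite{Pro12,Fuentes,Loginov}). The corresponding threefolds are Fano. One might therefore expect the two classification problems to differ by finitely many groups. This is not so.

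\begin{theorem}\label{theorem:Cremona}
All groups of types {\rm(C1), (C4), (D1)} and {\rm(T)} embed into $\Cr_3(\CC)$. On the other hand, let $p>10^{21}$ be a prime with $p\equiv2\pmod 3$, and let $\SL_2(\bF_3)$ act non-trivially on $\mumu_p^2$ through its quotient of order $3$. Then the group
\[
\mumu_p^2\rtimes\SL_2(\bF_3)
\]
acts faithfully on a rationally connected threefold, but does not embed into $\Cr_3(\CC)$.
\end{theorem}

We do not list the finitely many exceptional groups, which include $\Alt_7$ and $\PSL_2(\bF_{11})$, and we have not tried to optimize the constant $10^{42}$. Nor do we decide in general which groups of types (C2), (C3) and (D2) embed into $\Cr_3(\CC)$.

The idea of obstructing actions on conic bundles by the Amitsur subgroup is taken from \cite{BCDP}, where it is applied to $6.\Alt_6$. Our description of this subgroup by commutators follows Bogomolov's method \cite{Bogomolov}; see also \cite{KT22,KT24}. The existence result in case (C2) rests on de Jong's period-index theorem \cite{deJong}. Fibrations of the kind used in Section~\ref{section:dP} were studied for $\PSL_2(\bF_7)$ by Krylov \cite{Krylov}, and toric Fano threefolds with large finite groups in \cite{CDK}. The proof of non-rationality uses Sarkisov's theorem \cite{Sar80,Sar82}.

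Here are some illustrations of Definition~\ref{def:types}.

\begin{example}
Every central extension of a finite subgroup of $\Cr_2(\CC)$ by $\mumu_2$ is of type (C2). In particular, $2.\Alt_6$ acts faithfully on a rationally connected threefold. This is one of the two cases left open in \cite{BCDP}.
\end{example}

\begin{example}
Let $N\simeq\mumu_2^4$ be the group of sign changes of the five coordinates of a diagonal quartic del Pezzo surface. Let a finite group $B\subset\PGL_2(\CC)$ act on $N$ through any homomorphism $B\to\Sym_5$. Then every corresponding extension of $B$ by $N$ is of type (D2). The group $\PSL_2(\bF_7)\times2.\Alt_5$ is also of type (D2): take for $S$ the double plane branched along the Klein quartic, and $N=\Aut(S)\simeq\PSL_2(\bF_7)\times\mumu_2$.
\end{example}

\section{Preliminaries}

\subsection{Notation}
We work over $\CC$. We write $\mumu_n$ for the cyclic group of order $n$, $Q_8$ for the quaternion group, and $T[n]$ for the $n$-torsion subgroup of a torus $T$.

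A \emph{$G$-conic bundle} (resp.\ a \emph{$G$-del Pezzo fibration}) is a projective threefold with a faithful action of $G$ and an equivariant morphism onto a rational surface (resp.\ onto $\PP^1$) whose generic fibre is a smooth conic (resp.\ a smooth del Pezzo surface). We impose no condition on the Picard rank. Such a threefold is rationally connected by \cite{GHS}.

Birational actions of finite groups can be regularized and resolved equivariantly. So, to construct such a fibration, it is enough to give its generic fibre with a faithful action of $G$ that covers an action on the function field of the base. For these facts and for the equivariant Minimal Model Program we refer to \cite{Pro21}.

\subsection{Semilinear representations}
Let a finite group $H$ act by $\CC$-automorphisms on a field $L\supset\CC$, with kernel $M$. Put $B=H/M$ and $K=L^B$. A \emph{semilinear representation} of $H$ is a finite-dimensional $L$-vector space $V$ with an additive action of $H$ such that $h(av)=h(a)h(v)$. The subgroup $M$ acts $L$-linearly.

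An $H$-invariant homomorphism $\chi\colon M\to\CC^*$ defines, by push-out, a central extension of $B$ by $\CC^*$. Let $\alpha_\chi\in H^2(B,\CC^*)$ be its class, and let $\beta_\chi$ be the image of $\alpha_\chi$ in $H^2(B,L^*)\subset\Br(K)$.

\begin{lemma}\label{lemma:semilinear}
Let $V$ be a semilinear representation of $H$.
\begin{enumerate}
\item The character of $M$ on $V$ is invariant under conjugation by $H$.
\item If $M$ acts trivially, then $V$ has a basis of $H$-invariant vectors. In particular, invariant vectors are Zariski dense in $V$.
\item A semilinear representation of dimension $r$ on which $M$ acts by $\chi$ exists if and only if the index of $\beta_\chi$ divides $r$. It is then unique up to isomorphism.
\end{enumerate}
\end{lemma}

\begin{proof}
The trace of $hmh^{-1}$ is the image under $h$ of the trace of $m$, which lies in $\CC$. This gives (1). Assertion (2) is Galois descent. The representations in (3) are the modules over the quotient of the skew group ring $L\rtimes H$ by the relations $m=\chi(m)$. This quotient is the crossed product algebra of class $\beta_\chi$, which is central simple of degree $|B|$ over $K$. If its index is $i$, then its unique simple module has dimension $i|B|$ over $K$, hence dimension $i$ over $L$.
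\end{proof}

\subsection{Brauer groups of surfaces}\label{subsection:Brauer}
Let $S$ be a smooth projective surface. A class $\beta\in\Br(\CC(S))$ has a residue along each irreducible curve in $S$. The curves with non-trivial residue form the \emph{ramification curve} of $\beta$. If $S$ is rational and all residues vanish, then $\beta=0$.

If $2\beta=0$, the residue along $\Gamma$ is an element of $\CC(\Gamma)^*$ modulo squares. By the reciprocity law \cite[Theorem~1]{AM}, if this element has odd order at a smooth point of $\Gamma$, then another component of the ramification curve passes through that point.

\begin{theorem}[{\cite{deJong}}]\label{theorem:deJong}
The index of a Brauer class over the function field of a complex surface is equal to its order.
\end{theorem}

\begin{theorem}[{\cite{Sar80,Sar82}}; see also {\cite{Pro18}}]\label{theorem:Sarkisov}
Let $C$ be a smooth conic over the function field of a smooth projective rational surface $S$. There are a birational morphism $S'\to S$ and a standard conic bundle $X'\to S'$ with generic fibre $C$. Its discriminant $\Delta'$ is the ramification curve of the Brauer class of $C$ on the smooth surface $S'$. If $|4K_{S'}+\Delta'|\neq\varnothing$, then $X'$ is not rational.
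\end{theorem}

\subsection{Bounds for Fano threefolds}
We need the following estimates.

\begin{theorem}\label{theorem:bounds}
Let $X$ be a Fano threefold with terminal singularities.
\begin{enumerate}
\item The linear system $|-97K_X|$ defines a birational map onto its image {\rm\cite{CJ}}.
\item One has $(-K_X)^3\leqslant324$ {\rm\cite{JZ}}.
\item Every finite subgroup of $\Aut(X)$ has a normal abelian subgroup of index at most $107\,495\,424$ {\rm\cite{PS}}.
\end{enumerate}
\end{theorem}

Assertion (1) is stated in \cite{CJ} for $\QQ$-factorial terminal weak Fano threefolds. One applies it to a small $\QQ$-factorialization of $X$.

\section{Amitsur subgroup}

Let a finite group $H$ act with kernel $M$ on a smooth projective rational surface $S$. Put $L=\CC(S)$, $B=H/M$ and $K=L^B$, and let $\chi\colon M\to\CC^*$ be an $H$-invariant homomorphism. Condition (2) below says that $\alpha_\chi$ belongs to the Amitsur subgroup $\Am(S,B)$ of \cite{BCDP}.

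\begin{proposition}\label{prop:Amitsur}
The following are equivalent:
\begin{enumerate}
\item there is a one-dimensional semilinear representation of $H$ on which $M$ acts by $\chi$;
\item there is an $H$-linearized invertible sheaf on $S$ on which $M$ acts by $\chi$;
\item $\chi([g,h])=1$ for every tied pair $(g,h)$ in $H$.
\end{enumerate}
\end{proposition}

\begin{proof}
Assume (1), and let $v$ be a non-zero vector of the representation. The sum of the $H$-translates of $\OOO_Sv$ is an $H$-linearized coherent sheaf of rank one. Its double dual is invertible, which gives (2).

Assume (2), and denote the sheaf by $\LLL$. Let $F$ be a connected component of the fixed locus of $g$ that is preserved by $h$. Since $F$ is smooth, connected and projective, $g$ acts on $\LLL|_F$ by a constant. So it commutes with $h$ on $\LLL|_F$, which gives (3).

Assume (3). By Lemma~\ref{lemma:semilinear}(3), we have to show that $\beta_\chi=0$. The surface $S/B$ is rational by Castelnuovo's theorem. Hence it is enough to show that $\beta_\chi$ has trivial residue at every divisorial valuation $v$ of $K$.

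Extend $v$ to a valuation $w$ of $L$, and let $I\subset D\subset B$ be its inertia and decomposition groups. Since the ground field is $\CC$, the group $I$ is cyclic and central in $D$. The center of $w$ on $S$ is irreducible, preserved by $D$ and fixed pointwise by $I$. So if $g\in H$ lifts a generator of $I$ and $h\in H$ lifts an element of $D$, then the pair $(g,h)$ is tied.

Let $\widehat D$ be the central extension of $D$ by $\CC^*$ given by $\alpha_\chi$. By (3), the preimage of $I$ is central in $\widehat D$. Since $\CC^*$ is divisible, $I$ lifts isomorphically to a central subgroup of $\widehat D$. Taking the quotient by this subgroup, we see that $\alpha_\chi|_D$ is inflated from $D/I$. Thus, over the completion $K_v$, the class $\beta_\chi$ is represented by a cocycle of the unramified extension $L_w^I/K_v$ whose values are units. Its residue is therefore trivial.
\end{proof}

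In particular, conditions (C3) and (C4) depend only on the equivariant birational class of the surface. They can be checked on the minimal surfaces of \cite{DI}.

\section{Conic bundles}

\begin{proposition}\label{prop:conic-necessary}
If there exists a $G$-conic bundle, then $G$ is of conic type.
\end{proposition}

\begin{proof}
We may assume that the base $S$ is smooth. Let $N$ be the kernel of the action on $S$, let $C$ be the generic fibre, and put $L=\CC(S)$. Then $N$ is a finite subgroup of $\Aut(C_{\overline L})=\PGL_2(\overline L)$. The space $V=H^0(C,T_C)$ is a three-dimensional semilinear representation of $G$, on which $N$ acts by the adjoint representation.

If $N$ is trivial or has order $2$, then $G$ is of type (C1) or (C2).

Suppose that $N$ is $\Alt_4$, $\Sym_4$ or $\Alt_5$. In the first two cases $\Aut(N)\simeq\Sym_4$. In the last case an outer automorphism exchanges the two irreducible characters of degree $3$, so $G$ acts on $N$ by inner automorphisms by Lemma~\ref{lemma:semilinear}(1). In all three cases conjugation gives a homomorphism $G\to\PGL_2(\CC)$ that is injective on $N$. Hence $G$ is of type (C1).

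Suppose that $N\simeq\mumu_2^2$. Then $V$ is the sum of three eigenlines, one for each non-trivial character of $N$. The eigenline of the character with kernel $\langle z\rangle$ is preserved by the centralizer of $z$. Proposition~\ref{prop:Amitsur} gives (C3).

In the remaining cases $N$ is cyclic or dihedral, and its rotation subgroup $M$ has order at least $3$. This subgroup is normal in $G$. It acts on $V$ by three distinct characters $1,\chi,\chi^{-1}$, where $\chi$ is faithful. The group $G$ permutes $\chi$ and $\chi^{-1}$, so each of its elements centralizes or inverts $M$. The centralizer of $M$ acts on $S$ with kernel $M$ and preserves the eigenline of $\chi$. Proposition~\ref{prop:Amitsur} gives (C4).
\end{proof}

\begin{proposition}\label{prop:conic-sufficient}
If $G$ is of conic type, then there exists a $G$-conic bundle. In cases {\rm(C1)} and {\rm(C4)} it can be chosen rational.
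\end{proposition}

\begin{proof}
In case (C1) we take the product of a rational surface and $\PP^1$. In the other cases, let $L$ be the function field of the surface in Definition~\ref{def:types}. We need a smooth conic over $L$ with a compatible action of $G$ that is faithful on $N$. Below, $w$ denotes a variable fixed by $G$.

\par\medskip\noindent
{\bf Case (C2).}
Let $\chi$ be the non-trivial character of $N$. Then $2\beta_\chi=0$, so the index of $\beta_\chi$ divides $2$ by Theorem~\ref{theorem:deJong}. By Lemma~\ref{lemma:semilinear}(3), there is a two-dimensional semilinear representation $E$ of $G$ on which $N$ acts by $\chi$. Since $N$ acts trivially on $S^2E$, Lemma~\ref{lemma:semilinear}(2) gives a non-degenerate invariant form $q\in S^2E$. The conic $w^2=q$ is as required.

\par\medskip\noindent
{\bf Case (C3).}
Choose one character in each $G$-orbit of non-trivial characters of $N$. Proposition~\ref{prop:Amitsur} gives a corresponding one-dimensional semilinear representation of its stabilizer. Induce these representations to $G$ and take their direct sum. We get a representation $V_1\oplus V_2\oplus V_3$, where $N$ acts on the lines $V_j$ by its three non-trivial characters. The subspace $V_1^2\oplus V_2^2\oplus V_3^2$ of the symmetric square is preserved by $G$, and $N$ acts trivially on it. So it contains an invariant form $q$ with three non-zero components. We take the conic $q=0$.

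\par\medskip\noindent
{\bf Case (C4).}
Let $H$ be the centralizer of $M$, and let $\chi$ be a faithful character of $M$. Let $V_1$ be the representation of $H$ given by Proposition~\ref{prop:Amitsur}. If $H=G$, then $N=M$, and we take the projective line $\PP(V_1\oplus Lw)$.

Otherwise $H$ has index $2$. The induced representation is $V_1\oplus V_2$, where $M$ acts on $V_2$ by $\chi^{-1}$. The group $N$ acts faithfully on this sum, and trivially on the line $V_1V_2$ in its symmetric square. Indeed, this is clear for $M$, and an element $s\in N\setminus M$ is an $L$-linear involution that fixes $v\cdot s(v)$ for $v\in V_1$. So $V_1V_2$ contains a non-zero invariant form $q$. We take the conic $w^2=q$. It has an $L$-point, so the resulting threefold is rational.
\end{proof}

\section{Del Pezzo fibrations}\label{section:dP}

\begin{proposition}\label{prop:dP-necessary}
Let $X\to\PP^1$ be a $G$-del Pezzo fibration, let $N$ be the kernel of the action on $\PP^1$, and let $S$ be a general fibre. Then $N$ and $S$ satisfy {\rm(D1)} or {\rm(D2)}.
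\end{proposition}

\begin{proof}
The group $N$ acts faithfully on $S$. If $X_\eta$ is the generic fibre, then $H^0(X_\eta,-mK_{X_\eta})$ is a semilinear representation of $G$, and $N$ has the same character on it as on $H^0(S,-mK_S)$. If $K_S^2\leqslant4$, then Lemma~\ref{lemma:semilinear}(1) gives (D2).

Suppose that $K_S^2\geqslant5$. Let $U\subset\PP^1$ be a non-empty invariant Zariski open set over which $X$ is a smooth family of del Pezzo surfaces. These surfaces are rigid, so the family is locally trivial in the analytic topology. Hence each $u\in U$ defines a conjugacy class of homomorphisms $N\to\Aut(S)$. Nearby homomorphisms from a finite group to a Lie group are conjugate \cite{Weil}. Since $U$ is connected, this class does not depend on $u$. An element $g\in G$ gives an isomorphism $X_u\to X_{g(u)}$ that carries the action of $n\in N$ to that of $gng^{-1}$. This proves (D1).
\end{proof}

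For the converse we pass to a cover of the base.

\begin{lemma}\label{lemma:cover}
Let $N$ be a normal subgroup of a finite group $G$, and let $G/N$ act faithfully on $\PP^1$. Let $\iota\colon N\to H$ be a homomorphism to a linear algebraic group. Suppose that for every $g\in G$ there is $h\in H$ with
\begin{equation}\label{eq:conjugate}
\iota(gng^{-1})=h\,\iota(n)\,h^{-1}\quad\text{for all } n\in N.
\end{equation}
Then there are a finite subgroup $\widetilde G\subset G\times H$ and a smooth irreducible projective curve $C$ such that:
\begin{enumerate}
\item the projection $\widetilde G\to G$ is surjective, and the graph $\widetilde N$ of $\iota$ is a normal subgroup of $\widetilde G$;
\item $\widetilde G$ acts on $C$ with kernel $\widetilde N$;
\item if $Z$ is the kernel of $\widetilde G\to G$, then $C/Z$ is $G$-isomorphic to $\PP^1$.
\end{enumerate}
\end{lemma}

\begin{proof}
The pairs $(g,h)$ satisfying \eqref{eq:conjugate} form an algebraic subgroup $\Pi\subset G\times H$. It maps onto $G$ and contains $\widetilde N$ as a normal subgroup. By \cite[Lemme~5.11]{BS}, some finite subgroup of $\Pi$ meets every connected component. Multiplying it by $\widetilde N$, we get a finite subgroup $\Phi\subset\Pi$ that contains $\widetilde N$ and maps onto $G$.

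Put $B=G/N$. Let $U\subset\PP^1/B$ be the complement of a non-empty finite set containing the branch points. The cover $\PP^1\to\PP^1/B$ is given by a surjection $\pi_1(U)\to B$. Since $\pi_1(U)$ is free, it lifts to a homomorphism $\pi_1(U)\to\Phi/\widetilde N$. Let $\widetilde G/\widetilde N$ be the image of this lift, and let $C$ be the corresponding connected Galois cover. They satisfy (1)--(3).
\end{proof}

\begin{proposition}\label{prop:dP-sufficient}
If $G$ is of del Pezzo type, then there exists a $G$-del Pezzo fibration. In case {\rm(D1)} it can be chosen rational.
\end{proposition}

\begin{proof}
We apply Lemma~\ref{lemma:cover} with a suitable group $H$. It is then enough to find a del Pezzo surface $Y$ over $\CC(C)$ with a compatible action of $\widetilde G$ that is faithful on $\widetilde N$. Indeed, $Z\cap\widetilde N=1$, so $Z$ is the Galois group of $\CC(C)$ over $\CC(\PP^1)$. By descent, $Y/Z$ is a del Pezzo surface over $\CC(\PP^1)$ with a faithful compatible action of $G$.

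\par\medskip\noindent
{\bf Case (D1).}
Take $H=\Aut(S)$, and let $Y$ be the generic fibre of $S\times C\to C$ with the diagonal action of $\widetilde G$. A del Pezzo surface of degree at least $5$ over $\CC(\PP^1)$ has a rational point, and hence is rational over this field \cite{MT}. So the resulting threefold is rational.

\par\medskip\noindent
{\bf Case (D2).}
The anticanonical ring $R$ of $S$ has an $N$-equivariant presentation
\[
R=S^\bullet V/(W),\qquad V=\bigoplus V_j,\qquad W\subset(S^\bullet V)_e,
\]
where $V_j$ is the space of generators of degree $j$. The numerical data are classical:
\[
\begin{array}{c|cccc}
K_S^2&4&3&2&1\\ \hline
\text{degrees of generators}&1,1,1,1,1&1,1,1,1&1,1,1,2&1,1,2,3\\
e&2&3&4&6\\
\dim W&2&1&1&1
\end{array}
\]
All generators have degree less than $e$. Moreover, $R_m=(S^\bullet V)_m$ for $m<e$, and $R_e=(S^\bullet V)_e/W$. By induction on the degree, (D2) implies that the characters of $N$ on each $V_j$ and on $W$ are $G$-invariant. So Lemma~\ref{lemma:cover} applies to
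\[
H=\GL(W)\times\prod_j\GL(V_j).
\]

Now $\widetilde G$ acts on $V$ and on $W$. Hence $\widetilde G/\widetilde N$ acts on the vector space
\[
\Omega=\Hom_N\big(W,(S^\bullet V)_e\big).
\]
Consider the maps in $\Omega$ whose image defines a smooth complete intersection surface that avoids the singular points of the weighted projective space and on which $N$ acts faithfully. They form a Zariski open subset $\Omega^\circ$, which is non-empty because of $S$. These surfaces are del Pezzo by adjunction. By Lemma~\ref{lemma:semilinear}(2), applied to $\Omega\otimes\CC(C)$, there is a $\widetilde G$-invariant $\CC(C)$-point of $\Omega^\circ$. It defines the required surface $Y$.
\end{proof}

\section{Fano threefolds}

\begin{proposition}\label{prop:Fano}
Let $X$ be a Fano threefold with terminal singularities, and let $G\subset\Aut(X)$ be a finite group with $|G|>10^{42}$. Then $X$ is $G$-birational to a projective threefold $Y$ such that $\Aut(Y)$ contains a non-trivial torus normalized by $G$.
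\end{proposition}

\begin{proof}
Put $V=H^0(X,-97K_X)^\vee$, and let $Y\subset\PP(V)$ be the image of $X$. By Theorem~\ref{theorem:bounds}, the map $X\dashrightarrow Y$ is birational, so $G\subset\PGL(V)$. The degree $d$ of $Y$ satisfies
\[
d\leqslant97^3\cdot324<3\cdot10^8.
\]
By the same theorem, $G$ has a normal abelian subgroup $A$ with
\[
|A|>\frac{10^{42}}{107\,495\,424}>(3\cdot10^8)^4>d^4.
\]

Let $V=V_0\oplus\dots\oplus V_r$ be the decomposition into eigenspaces of $A$. Let $D\subset\PGL(V)$ be the torus of transformations that are scalar on each $V_j$. It contains $A$ and is normalized by $G$. The same is true of the stabilizer $D_Y$ of $Y$ in $D$. Since $Y$ is irreducible and spans $\PP(V)$, the group $D_Y$ acts faithfully on $Y$. So it is enough to show that $D_Y$ is infinite; its identity component is then the required torus.

Regard $D$ as the open torus in $\PP^r$. Choose $y\in Y$ with non-zero components in all the $V_j$. The map $\delta\mapsto\delta y$ embeds $\PP^r$ linearly into $\PP(V)$. Thus
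\[
Z_0=\{\delta\in\PP^r\mid \delta y\in Y\}
\]
is a linear section of $Y$. Its irreducible components have dimension at most $3$, and the sum of their degrees is at most $d$.

The variety $Y$ is cut out set-theoretically by forms of degree $d$. Let $Z\subset Z_0$ be the common zero locus of the forms $\delta\mapsto f(\delta y')$, where $f$ runs through these equations and $y'$ runs through $Y$. Then $D_Y=Z\cap D$. We obtain $Z$ from $Z_0$ by repeatedly cutting each component not contained in $Z$ with one such form that does not vanish on it. Each cut lowers the dimension, so B\'ezout's theorem shows that $Z$ has at most $d\cdot d^3$ irreducible components. If $D_Y$ were finite, each of its points would be a component of $Z$. This would give $|A|\leqslant d^4$, a contradiction.
\end{proof}

\section{Proof of main result}

Theorem~\ref{theorem:fibrations} follows from Propositions~\ref{prop:conic-necessary}, \ref{prop:conic-sufficient}, \ref{prop:dP-necessary} and~\ref{prop:dP-sufficient}. Groups of type (T) act faithfully on $(\CC^*)^3$. Together with the same propositions, this gives the existence part of Theorem~\ref{theorem:main} and the first assertion of Theorem~\ref{theorem:Cremona}. The rest of Theorem~\ref{theorem:main} follows from Theorem~\ref{theorem:fibrations} and the next statement.

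\begin{proposition}\label{prop:trichotomy}
Let a finite group $G$ with $|G|>10^{42}$ act faithfully on a rationally connected threefold $X$. Then either $G$ is of type {\rm(T)}, or $X$ is $G$-birational to a $G$-conic bundle or a $G$-del Pezzo fibration.
\end{proposition}

\begin{proof}
We may assume that $X$ is a $G$-Mori fibre space. If the base has positive dimension, we are done: the base is rational, and the generic fibre is smooth because terminal threefold singularities are isolated.

Otherwise $X$ is a Fano threefold. Let $Y$ and the torus $T$ be given by Proposition~\ref{prop:Fano}. A faithful action of a torus is generically free, so $\dim T\leqslant3$. If $\dim T=3$, then $G$ preserves the open orbit. The automorphism group of this orbit is $(\CC^*)^3\rtimes\GL_3(\ZZ)$, so $G$ is of type (T).

If $\dim T\leqslant2$, then the rational quotient by $T$ is a $G$-equivariant map onto a curve or a surface, and its general fibres are rational. Resolve this map equivariantly and run the $G$-equivariant Minimal Model Program over its target. The result is a $G$-Mori fibre space whose base has positive dimension.
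\end{proof}

\section{\texorpdfstring{$\mumu_p^2\rtimes\SL_2(\bF_3)$}{An infinite series outside the Cremona group}}

In this section we finish the proof of Theorem~\ref{theorem:Cremona}. Let $p$ be as in that theorem, and put $P=\mumu_p^2$ and $G=P\rtimes\SL_2(\bF_3)$. Then $|G|=24p^2>10^{42}$. Since $p\equiv2\pmod3$, every automorphism of $P$ of order $3$ acts irreducibly. Thus $P$ is a minimal normal subgroup of $G$. Note that neither $P$ nor $Q_8$ embeds into $\PGL_2(\CC)$.

Let $z$ be the central involution of $G$, and put $B=G/\langle z\rangle$. Let $T\subset\PGL_3(\CC)$ be the diagonal torus, and let $\sigma$ be a cyclic permutation of the coordinates. Then
\[
B\simeq T[2p]\rtimes\langle\sigma\rangle\subset\PGL_3(\CC).
\]
So $G$ is of type (C2), and it acts faithfully on a rationally connected threefold. Let $X$ be any such threefold. We have to show that $X$ is not rational.

\begin{lemma}\label{lemma:dP-P}
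Let $S$ be a smooth del Pezzo surface with $P\subset\Aut(S)$. Then $K_S^2\geqslant6$. Suppose that $\theta\in\Aut(S)$ normalizes $P$ and induces on it an automorphism of order $3$. Then $K_S^2\in\{6,9\}$, the centralizer of $P$ in $\Aut(S)$ is a two-dimensional torus, and $\theta$ permutes the three involutions of this torus cyclically.
\end{lemma}

\begin{proof}
If $K_S^2\leqslant5$, then $\Aut(S)$ is finite, and its order has no prime divisor greater than $7$ (see \cite{DI}). If $K_S^2\in\{7,8\}$, then $S$ has one or two conic bundle structures, and each is preserved by $P$ and $\theta^2$. By irreducibility, $P$ would act faithfully on the base or on a general fibre, which is impossible.

In the remaining cases $\Aut(S)$ is $\PGL_3(\CC)$ or $T\rtimes(\Sym_3\times\mumu_2)$, and we may assume that $P=T[p]$. The normalizer of $P$ is $T\rtimes W$, where $W\subset\GL_2(\ZZ)$ is finite and acts faithfully on $P$. So the centralizer of $P$ is $T$, and the image of $\theta$ in $W$ has order $3$. Such an element fixes no involution of $T$.
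\end{proof}

\begin{corollary}\label{cor:surface}
The group $G$ does not embed into $\Cr_2(\CC)$. Every rational two-dimensional $B$-Mori fibre space with a faithful action of $B$ is $\PP^2$, and the image of $B$ in $\PGL_3(\CC)$ is conjugate to $T[2p]\rtimes\langle\sigma\rangle$.
\end{corollary}

\begin{proof}
As above, neither group acts faithfully on a conic bundle over $\PP^1$. By Lemma~\ref{lemma:dP-P}, the group $G$ does not act faithfully on a del Pezzo surface, because $z$ is central. By the same lemma, $B$ can act only in degree $6$ or $9$, with its subgroup of index $3$ inside the torus. In degree $6$ the invariant Picard group then has rank $2$, so only $\PP^2$ remains.
\end{proof}

\begin{lemma}\label{lemma:model}
The threefold $X$ is $G$-birational to a $G$-conic bundle, and the kernel of the action on its base is $\langle z\rangle$.
\end{lemma}

\begin{proof}
We use Proposition~\ref{prop:trichotomy}. Suppose that $G\subset(\CC^*)^3\rtimes\GL_3(\ZZ)$. Then $P\subset(\CC^*)^3$. Since $Q_8$ centralizes $P$ and $p$ is odd, the image of $Q_8$ in $\GL_3(\ZZ)$ fixes a sublattice of rank $2$ pointwise. So this image has order at most $2$. Then $Q_8\cap(\CC^*)^3$ is an abelian subgroup of index at most $2$ in $Q_8$ that is normal in $\SL_2(\bF_3)$. There is no such subgroup.

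Suppose that there is a $G$-del Pezzo fibration. The kernel of the action on $\PP^1$ contains $P$ and $z$. By Lemma~\ref{lemma:dP-P}, a general fibre has degree at least $6$, so (D1) holds by Proposition~\ref{prop:dP-necessary}. Hence some automorphism of the fibre commutes with $z$ and acts on $P$ with order $3$. This contradicts Lemma~\ref{lemma:dP-P}.

Thus $X$ is $G$-birational to a $G$-conic bundle. The kernel of the action on the base is normal in $G$ and embeds into $\PGL_2(\CC)$. So it meets $P$ trivially, lies in $Q_8$, and equals $1$ or $\langle z\rangle$. It is not trivial by Corollary~\ref{cor:surface}.
\end{proof}

Let $L$ be the function field of the base, let $C$ be the generic fibre, and let $\beta\in\Br(L)$ be the class of $C$. This class is $B$-invariant.

\begin{lemma}\label{lemma:degree}
Let $\PP^2$ be a model of $L$ on which $B$ acts as $T[2p]\rtimes\langle\sigma\rangle$. Then the ramification curve of $\beta$ in $\PP^2$ has degree at least $2p$.
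\end{lemma}

\begin{proof}
Identify $T$ with its open orbit. It is enough to show that the ramification curve meets $T$. Indeed, the components that meet $T$ then form a $T[2p]$-invariant curve containing no coordinate line, and all exponents in the equation of such a curve are divisible by $2p$.

\par\medskip\noindent
{\bf Step 1.} We find the equation of $C$.
The eigenspaces of $z$ in $H^0(C,T_C)$ with eigenvalues $1$ and $-1$ have dimensions $1$ and $2$. By Lemma~\ref{lemma:semilinear}, the first is spanned by an invariant vector $w$. The second is isomorphic to $E\otimes L$, where $E$ is the representation of $G$ given by $\SL_2(\bF_3)\subset\SL_2(\CC)$. The anticanonical equation of $C$ is non-degenerate and spans a $G$-stable line. So it can be written as $w^2=q$, with $q\in S^2E\otimes L$ invariant. In a suitable basis $u,v$ of $E$ we have
\[
q=q_0\cdot2uv+q_1\cdot(u^2+v^2)+q_2\cdot i(u^2-v^2),\qquad q_j\in L,
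\]
where the three binary forms are eigenvectors for the three non-trivial characters of $Q_8/\langle z\rangle=T[2]$. Thus $q_0,q_1,q_2$ are eigenfunctions for these characters. An element of order $3$ in $\SL_2(\bF_3)$ permutes them cyclically up to constant factors. In particular, none of them is zero.

\par\medskip\noindent
{\bf Step 2.} We choose a toric divisor.
Let $\Lambda$ be the lattice of cocharacters of $T$. Each $\nu\in\Lambda\otimes\RR$ defines a monomial valuation of $L$, and $\nu(q_j)$ is continuous in $\nu$. Away from finitely many rational rays, $q_j$ has a leading monomial, whose exponent $m_j$ is locally constant, and $\nu(q_j)=\langle\nu,m_j\rangle$. The leading monomial has the same $T[2]$-character as $q_j$. So $m_0,m_1,m_2$ represent the three non-zero classes modulo $2$. In particular they are distinct, and after removing finitely many more rational rays the three numbers $\nu(q_j)$ are distinct.

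The index $j$ for which $\nu(q_j)$ is smallest is constant on each remaining sector. By the symmetry of order $3$, it is not the same on all sectors. So it changes across some ray. Using this symmetry again, we may assume that it changes between $1$ and $2$. From now on, $\nu$ is the primitive generator of this ray. By continuity, $\nu(q_1)=\nu(q_2)\leqslant\nu(q_0)$. Since $\nu$ is primitive, exactly two of these three integers are odd. Hence
\[
\nu(q_1)=\nu(q_2)\ \text{ is odd},\qquad \nu(q_0)>\nu(q_1).
\]

Choose monomial coordinates $s,t$ on $T$ with $\nu(s)=1$ and $\nu(t)=0$. Then $\nu$ is the valuation of the divisor $D=\{s=0\}$ in $\CC\times\CC^*\supset T$. Let $r\in\CC(t)$ be the restriction of $q_2/q_1$ to $D$. The $T[2]$-character of $q_2/q_1$ is non-trivial and $\nu(q_2/q_1)=0$, so this character is that of $t$. Thus $r(-t)=-r(t)$.

Replace the weight of $t$ by a small number $\varepsilon$. The valuation of $q_2/q_1$ becomes $\varepsilon\ord_0(r)$ for $\varepsilon>0$, and $|\varepsilon|\ord_\infty(r)$ for $\varepsilon<0$. By the choice of the ray, these have opposite signs. So $r$ has a zero at one of the points $0,\infty$ and a pole at the other.

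\par\medskip\noindent
{\bf Step 3.} We compute the residue along $D$.
Put $a=q_1+iq_2$ and $b=q_1-iq_2$, so that $q=au^2+2q_0uv+bv^2$. Since $r$ is not constant, $\nu(a)=\nu(b)=\nu(q_1)$. Completing the square, we see that $\beta$ is the class of the quaternion algebra
\[
\left(a,\ \frac{ab-q_0^2}{a^2}\right).
\]
The first entry has odd valuation and the second has valuation zero. Hence the residue of $\beta$ along $D$ is the class of
\[
\rho=\frac{1-ir}{1+ir}.
\]
By Step~2, we have $\rho(t)\rho(-t)=1$ and $\{\rho(0),\rho(\infty)\}=\{1,-1\}$.

Suppose that $\rho=\tau^2$ with $\tau\in\CC(t)$. Then $\tau(t)\tau(-t)$ is constant. But it takes the value $\rho(0)$ at $0$ and the value $\rho(\infty)$ at $\infty$, a contradiction. So $\rho$ is not a square, and it has odd order at some $t_0\in\CC^*$. By reciprocity (see \ref{subsection:Brauer}), $\beta$ is ramified along a curve other than $D$ through the point $(0,t_0)$. This curve meets $T$.
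\end{proof}

Choose a smooth projective $B$-surface $S$ with function field $L$ on which the ramification curve $\Delta$ of $\beta$ has simple normal crossings.

\begin{lemma}\label{lemma:effective}
The linear system $|4K_S+\Delta|$ is not empty.
\end{lemma}

\begin{proof}
Let $S_1$ be any smooth projective model of $L$, with ramification curve $\Delta_1$. Every component $\Gamma$ of $\Delta_1$ satisfies
\[
(K_{S_1}+\Delta_1)\cdot\Gamma=2p_a(\Gamma)-2+(\Delta_1-\Gamma)\cdot\Gamma\geqslant0.
\]
Indeed, if $p_a(\Gamma)=0$, then the residue along $\Gamma\simeq\PP^1$ has odd order at two points at least, and reciprocity applies. It follows that every irreducible curve that is negative on $4K_{S_1}+\Delta_1$ is also negative on $K_{S_1}$.

Run the $B$-equivariant Minimal Model Program for the klt pair $(S,\frac14\Delta)$. By the above, every contracted ray is $K$-negative, so all surfaces that appear are smooth. Let $(S_1,\frac14\Delta_1)$ be the last pair. If it has a Mori fibre structure, then $S_1=\PP^2$ as in Corollary~\ref{cor:surface}, and $\deg\Delta_1<12$. This contradicts Lemma~\ref{lemma:degree}.

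So $F=4K_{S_1}+\Delta_1$ is nef. In particular $\Delta_1\neq0$, because $S_1$ is rational. We have
\[
F-K_{S_1}=\tfrac34F+\tfrac14\Delta_1.
\]
Therefore $h^0(K_{S_1}-F)=0$, and the Riemann--Roch formula gives
\[
h^0(F)\geqslant1+\tfrac12F\cdot(F-K_{S_1})\geqslant1.
\]
Finally, $4K_S+\Delta$ is the sum of the pull-back of $F$ and an effective exceptional divisor.
\end{proof}

\begin{proof}[End of the proof of Theorem~\ref{theorem:Cremona}]
Let $X'\to S'$ be the standard model given by Theorem~\ref{theorem:Sarkisov}. The morphism $S'\to S$ is a sequence of blow-ups of points, and at each of them the proper transform of $\Delta$ has multiplicity at most $2$. Since $\Delta'$ contains the proper transform of $\Delta$, the divisor $4K_{S'}+\Delta'$ is the sum of the pull-back of $4K_S+\Delta$ and an effective divisor. By Lemma~\ref{lemma:effective}, we get $|4K_{S'}+\Delta'|\neq\varnothing$. Hence $X'$ is not rational, and neither is $X$.
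\end{proof}

\end{document}
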